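\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem*{thmig}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ab}{ab}
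\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Abel's theorem on Zariski neighbourhoods]{Abel's theorem on Zariski neighbourhoods: codimension two and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for rational equivalence in terms of singular cohomology. After passing to an affine bundle, every cycle on a smooth complex variety is the restriction of a Chern class on a space of idempotent matrices. We prove that a cycle of codimension two vanishes in the rational Chow group if and only if this class is homologically trivial on a Zariski neighbourhood of the variety. For zero-cycles on projective surfaces the criterion holds integrally. We then prove that the criterion holds in codimension $p$ if and only if homological and numerical equivalence agree for cycles of dimension $p-1$. In particular, Grothendieck's standard conjectures over $\CC$ are equivalent to the injectivity of the cycle class map on complements of hypersurfaces in the varieties $(\PP^1)^N$.
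\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $z$ be an algebraic cycle on a smooth complex variety $X$. Can one tell whether $z$ is rationally equivalent to zero by integrating algebraic differential forms over topological chains?

For divisors on a projective variety, the answer is Abel's theorem: the cohomology class and the Abel--Jacobi invariant form a complete set of obstructions. These invariants are defined in every codimension, but they are already insufficient in codimension two.

\begin{thmig}[Mumford, \cite{Mum69}]
Let $X$ be a smooth projective surface carrying a non-zero holomorphic $2$-form. Then the group of zero-cycles of degree $0$ on $X$ is infinite dimensional. In particular, the Abel--Jacobi map is not injective on it.
\end{thmig}

The problem of finding a substitute for Abel's theorem has been studied ever since. Green proposed a higher Abel--Jacobi map for surfaces in \cite{Gre98}, and Voisin showed in \cite{Voi99} that it is not injective. Asakura \cite{Asa00}, Lewis \cite{Lew01}, M.~Saito \cite{Sai01} and Green--Griffiths \cite{GG03} defined finer invariants by spreading the cycle over $\overline\QQ$. The completeness of their invariants rests on the Bloch--Beilinson conjecture over number fields, which is open even for zero-cycles on surfaces. In another direction, Bloch and Ogus \cite{BO74} described cycles modulo algebraic equivalence through the Zariski sheaves associated with singular cohomology, and Gillet \cite{Gil84} did the same for rational equivalence using Deligne cohomology. Those descriptions are unconditional. They come from Gersten resolutions, in which the group of cycles is one of the terms.

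Our first theorem gives a complete obstruction in codimension two, which consists of the periods of a single closed form. Chow groups will have rational coefficients. By Jouanolou's trick we may assume that $X$ is a closed subvariety of $\Aff^m$. A non-zero multiple of a given class $z\in\CH^2(X)$ is then of the form $\ch_2(E)$, where $E$ is the image of an idempotent $N\times N$ matrix over $\cO(X)$, say of rank $r$. This matrix embeds $X$ in
\[
P=\Idem_{r,N}\times\Aff^m,
\]
where $\Idem_{r,N}$ is the variety of all idempotent matrices $e$ of size $N$ and rank $r$.

\begin{thmi}[see Theorem \ref{thm:criterion}, Cor. \ref{cor:forms}]\label{thmA}
For any choice of the above data, the following conditions are equivalent:
\begin{enumerate}
\item $z=0$ in $\CH^2(X)$;
\item there is a Zariski neighbourhood $U$ of $X$ in $P$ such that
\[
\int_\gamma \tr\big(e\,(de)^4\big)=0\quad\text{for all }\gamma\in H_4(U(\CC),\ZZ);
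\]
\item $\tr\big(e\,(de)^4\big)=d(\eta/f)$ for an algebraic $3$-form $\eta$ on $P$ and a regular function $f$ on $P$ which is equal to $1$ on $X$.
\end{enumerate}
\end{thmi}

The choice of topology is essential. On tubular or formal neighbourhoods, the same form only remembers the cohomology class of $z$. The theorem extends to singular affine schemes. For zero-cycles on projective surfaces it holds with integral coefficients (Corollary \ref{cor:surfaces}). It also shows that algebraic triviality of a vector bundle on a smooth affine surface is a topological property of Zariski neighbourhoods (Corollary \ref{cor:oka}).

The proof of Theorem \ref{thmA} is short, and combines two known ideas. The first is that an isomorphism of projective modules lifts modulo the Jacobson radical \cite{Bas68}. The second is due to Voisin \cite{Voi13}: if the cycle class map of a smooth projective variety is injective, then so is that of each open subset, unconditionally in codimension two and under the standard conjectures in general. Our observation is that these open subsets, however special they look, see all rational equivalences on all varieties.

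\medskip{\bf Higher codimension.}
The criterion of Theorem \ref{thmA} makes sense in any codimension $p$, with the form $\tr(e\,(de)^{2p})$. We do not prove it unconditionally for $p\geq3$. Our second theorem identifies exactly what is missing, one codimension at a time.

\begin{thmi}[see Theorem \ref{thm:equivalence}]\label{thmB}
Let $p\geq1$. The following assertions are equivalent:
\begin{enumerate}
\item the criterion of Theorem \ref{thmA} holds for all cycles of codimension $p$ on smooth varieties;
\item for every $N$ and every affine open subset $U$ of $(\PP^1)^N$, the cycle class map $\CH^p(U)\to H^{2p}(U,\QQ)$ is injective;
\item on every smooth projective complex variety, numerically trivial cycles of dimension $p-1$ are homologically trivial.
\end{enumerate}
\end{thmi}

Over $\CC$, assertion (3) for all $p$ is equivalent to Grothendieck's standard conjectures \cite{Kle94}. These conjectures only mention homological and numerical equivalence. Theorem \ref{thmB} shows that they amount to a topological description of \emph{rational} equivalence. It also shows that the hypothesis in Voisin's result is necessary, even when the ambient variety is a product of projective lines.

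The main point is the implication from (2) to (3). Given a cycle $u$ of dimension $p-1$ on a variety of arbitrary dimension, we construct a resultant hypersurface whose complement detects $u$ in degree exactly $2p$.

\bigskip
\noindent\textbf{Possible developments.}
We have no bound on the degree of the function $f$, so Theorem \ref{thmA} is not an algorithm. Nor does it settle the completeness of the invariants obtained by spreading. It does translate the Bloch--Beilinson conjecture in codimension two into a statement about periods: for a cycle on a smooth projective variety over $\overline\QQ$, the vanishing of the Deligne class should imply condition (2) of Theorem \ref{thmA}. It would be interesting to have direct topological methods for checking this condition.

\section*{Plan of the paper}

Section 2 introduces the ambient spaces and proves that a rational equivalence on a closed subvariety extends to a Zariski neighbourhood. This gives a cycle class which is independent of all choices (Proposition \ref{prop:abel}).

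Section 3 compares rational and homological equivalence on the neighbourhoods. It contains Theorem \ref{thmA} and its integral refinements.

Section 4 constructs the resultant hypersurfaces and proves Theorem \ref{thmB}.

\section*{Notations and conventions}

Schemes are quasi-projective over $\CC$, and varieties are integral. The words open and neighbourhood refer to the Zariski topology. Unless other coefficients are displayed, Chow groups and singular cohomology have rational coefficients. We write $\cl$ for the cycle class map and $W_\bullet$ for Deligne's weight filtration, and we omit Tate twists in singular cohomology.

We denote by $K_0(X)$ the Grothendieck group of vector bundles. For $X$ smooth, the Chern character $\ch:K_0(X)_\QQ\to\CH^*(X)$ is an isomorphism which commutes with pullbacks \cite[Ex. 15.2.16]{Ful98}. We will use the following two results of Deligne.

\begin{thmig}[{\cite[Cor. 3.2.17]{Del71}, \cite[Cor. 8.2.8]{Del74}}]
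Let $V$ be a smooth projective variety, $U\subset V$ a dense open subset, and $g:T'\to V$ the disjoint union of resolutions of the irreducible components of $V\setminus U$. Then the restriction map $H^n(V)\to H^n(U)$ has image $W_nH^n(U)$, and its kernel is the degree $n$ part of $g_*H^*(T')$.
\end{thmig}

For $d\geq 0$, we denote by $(D_d)$ the assertion that, on every smooth projective variety, numerically trivial cycles of dimension $d$ are homologically trivial. Taking products with $\PP^1$ shows that $(D_{d+1})$ implies $(D_d)$.

The assertions $(D_0)$ and $(D_1)$ are true (see \cite{Lie68}). Indeed, on a variety of dimension $n$ the Hodge classes of degrees $2$ and $2n-2$ are in perfect duality, and those of degree $2$ are algebraic by Lefschetz's theorem.

\section{Zariski neighbourhoods and the Abel class}

\subsection{Model spaces}

\begin{num}\label{num:idem}
Sending an idempotent matrix to its image defines a morphism from $\Idem_{r,N}$ to the Grassmannian of $r$-planes in $\CC^N$. It is a torsor under the vector bundle $\mathcal Hom(\mathcal Q,\mathcal S)$, where $\mathcal S$ and $\mathcal Q$ are the universal subbundle and quotient bundle. The variety $\Idem_{r,N}$ is smooth and affine. We write $\cE$ for the image of the universal idempotent $e$, and use the same letter for its pullback to $\Idem_{r,N}\times\Aff^m$.
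\end{num}

\begin{df}
A \emph{model space} is a finite product of varieties of the form $\Idem_{r,N}$ or $\Aff^1$.
\end{df}

\begin{lm}\label{lm:compactification}
Every model space $P$ is a dense open subset of a smooth projective variety $\overline P$ with no odd cohomology, whose integral cycle class map is an isomorphism.
\end{lm}

\begin{proof}
The space $P$ is a torsor under a vector bundle $\mathcal V$ over a product of Grassmannians. It is therefore the space of splittings of an extension
\[
0\to\mathcal V\to\mathcal V'\to\cO\to0.
\]
Take for $\overline P$ the projective bundle of lines in $\mathcal V'$. The assertions follow from the Schubert decomposition and the projective bundle formula.
\end{proof}

\begin{df}
Let $X$ be a smooth affine variety and $z\in\CH^p(X)$. A \emph{presentation} of $z$ consists of a closed immersion of $X$ in a model space $P$ and a class $c\in\CH^p(P)$ such that $c|_X=z$.
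\end{df}

\begin{lm}\label{lm:presentation}
Every class $z\in\CH^p(X)$ with $p\geq1$ has a presentation in which $P=\Idem_{r,N}\times\Aff^m$ and $c$ is a non-zero rational multiple of $\ch_p(\cE)$.
\end{lm}

\begin{proof}
On the affine variety $X$, every vector bundle is a direct factor of a trivial one. Hence a positive multiple of $\ch^{-1}(z)$ can be written $[E]-[\cO^s]$, with $E$ the image of an idempotent matrix. This matrix is a morphism $X\to\Idem_{r,N}$ which pulls $\cE$ back to $E$. Its product with a closed immersion $X\to\Aff^m$ is a closed immersion.
\end{proof}

\begin{num}\label{num:jouanolou}
Let $X$ be any smooth variety. By \cite{Jou73}, there is a torsor $X'\to X$ under a vector bundle such that $X'$ is affine. We call it a \emph{Jouanolou torsor}. Pullback to $X'$ is an isomorphism on integral Chow groups, on $K_0$ and on cohomology. A presentation of a cycle on $X$ means a presentation of its pullback to some Jouanolou torsor.
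\end{num}

\subsection{Extension of rational equivalences}

The following form of Nakayama's lemma is classical (see \cite{Bas68}).

\begin{lm}\label{lm:nakayama}
Let $X$ be a closed subscheme of an affine scheme $P$, and let $E,F$ be vector bundles on $P$. If $E|_X\simeq F|_X$, then $E|_U\simeq F|_U$ for some neighbourhood $U$ of $X$.
\end{lm}

\begin{proof}
Since $P$ is affine, the given section of $\mathcal Hom(E,F)|_X$ lifts to $P$. The locus where the lift is an isomorphism is open and contains $X$.
\end{proof}

\begin{prop}\label{prop:extension}
Let $X$ be a closed subscheme of a smooth affine variety $P$, and let $c\in\CH^p(P)$. The following conditions are equivalent:
\begin{enumerate}
\item $\ch^{-1}(c)$ restricts to zero in $K_0(X)_\QQ$;
\item $c$ restricts to zero in $\CH^p(U)$ for some neighbourhood $U$ of $X$.
\end{enumerate}
When $X$ is smooth, they are also equivalent to the vanishing of $c|_X$ in $\CH^p(X)$.
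\end{prop}

\begin{proof}
The naturality of the Chern character shows that (2) implies (1), and gives the last assertion.

Assume (1). We can write a positive multiple of $\ch^{-1}(c)$ as $[E]-[F]$, in such a way that $[E|_X]=[F|_X]$ in the integral group $K_0(X)$. As $X$ is affine, the bundles $E|_X$ and $F|_X$ are stably isomorphic. After adding the same trivial bundle to $E$ and $F$, Lemma \ref{lm:nakayama} provides a neighbourhood $U$ on which $E$ and $F$ are isomorphic. Then $c|_U=0$.
\end{proof}

\subsection{The Abel class}

We now assemble all presentations into a canonical invariant.

\begin{num}
Let $X$ be a smooth affine variety. Let $S$ be a finite set of regular functions and idempotent matrices over $\cO(X)$. It defines a morphism $f_S:X\to P_S$ to a model space, with one factor for each element of $S$.

Consider the pairs $(S,U)$, where $U\subset P_S$ is an open subset containing $f_S(X)$. Put $(S,U)\leq(S',U')$ if $S\subset S'$ and the projection maps $U'$ into $U$. This is a directed set, and we define
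\[
\bH^n(X)=\varinjlim_{(S,U)}H^n(U).
\]
It is an inductive limit of mixed Hodge structures.

Let $\varphi:Y\to X$ be a morphism of smooth affine varieties. There is a map $\delta:P_{\varphi^*S}\to P_S$, given by repeating coordinates, such that $\delta\circ f_{\varphi^*S}=f_S\circ\varphi$. The maps $H^n(U)\to H^n(\delta^{-1}U)$ make $\bH^n$ a contravariant functor.
\end{num}

\begin{prop}\label{prop:abel}
There is a unique ring homomorphism
\[
\ab:\CH^*(X)\to\bH^{2*}(X)
\]
which sends $f_S^*c$ to the image of $\cl(c)$, for all $S$ and all $c\in\CH^*(P_S)$. It is natural in $X$, and its image in degree $2p$ is $W_{2p}\bH^{2p}(X)$.
\end{prop}

We call $\ab(z)$ the \emph{Abel class} of $z$.

\begin{proof}
Every class is of the form $f_S^*c$ by Lemma \ref{lm:presentation}. Suppose that $f_S^*c=f_{S'}^*c'$. Choose $S''$ containing $S$, $S'$ and a set of generators of the algebra $\cO(X)$. Then $f_{S''}$ is a closed immersion. By Proposition \ref{prop:extension}, the pullbacks of $c$ and $c'$ agree on a neighbourhood of $X$ in $P_{S''}$. So $\ab$ is well defined.

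Any two classes come from a common $P_S$, so that $\ab$ is a ring homomorphism. Naturality follows from the definition. Finally, Lemma \ref{lm:compactification} and Deligne's theorem show that $W_{2p}H^{2p}(U)$ is the image of $\CH^p(P_S)$, for every pair $(S,U)$. This determines the image of $\ab$.
\end{proof}

\section{The criterion for rational equivalence}

\subsection{Cycles with support}

The next proposition is essentially due to Voisin \cite{Voi13}. We give a proof by duality, in order to record which case of the standard conjectures is needed.

\begin{prop}\label{prop:support}
Let $V$ be a smooth projective variety such that $\cl:\CH^*(V)\to H^{2*}(V)$ is an isomorphism, and let $U\subset V$ be a dense open subset. If $(D_{p-1})$ holds, then $\cl:\CH^p(U)\to H^{2p}(U)$ is injective.
\end{prop}

\begin{proof}
Let $g_j:T_j\to V$ be resolutions of the components of $V\setminus U$, and let $e_j\geq1$ be their codimensions. Identify $\CH^p(V)$ with $H^{2p}(V)$, and put
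\[
I_{\mathrm{alg}}=\sum_j g_{j*}\CH^{p-e_j}(T_j),\qquad
I_{\mathrm{top}}=\sum_j g_{j*}H^{2p-2e_j}(T_j).
\]
The localization sequence gives $\CH^p(U)=\CH^p(V)/I_{\mathrm{alg}}$. By Deligne's theorem, $I_{\mathrm{top}}$ is the kernel of the map to $H^{2p}(U)$. So we have to show that $I_{\mathrm{alg}}=I_{\mathrm{top}}$.

By Poincar\'e duality and the assumption on $V$, the dual of $H^{2p}(V)$ is $\CH_p(V)$. By the projection formula, a class $a\in\CH_p(V)$ is orthogonal to $I_{\mathrm{alg}}$ if and only if all the cycles $g_j^*a$ are numerically trivial. It is orthogonal to $I_{\mathrm{top}}$ if and only if they are all homologically trivial. The cycle $g_j^*a$ has dimension $p-e_j\leq p-1$, so the two conditions coincide.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $p\geq1$. Assume that $p\leq2$, or more generally that $(D_{p-1})$ holds.
\begin{enumerate}
\item Let $X$ be any closed subscheme of a model space $P$, and let $c\in\CH^p(P)$. Then $\ch^{-1}(c)$ restricts to zero in $K_0(X)_\QQ$ if and only if $\cl(c)$ vanishes on a neighbourhood of $X$.
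\item Let $z$ be a cycle of codimension $p$ on a smooth variety, with a presentation $(X\subset P,c)$. Then $z=0$ if and only if $\cl(c)$ vanishes on a neighbourhood of $X$.
\item For every smooth affine variety $X$, the Abel class is an isomorphism
\[
\CH^p(X)\xrightarrow{\ \sim\ }W_{2p}\bH^{2p}(X).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $U$ be an open subset of a model space. By Lemma \ref{lm:compactification} and Proposition \ref{prop:support}, a class in $\CH^p(U)$ vanishes if and only if its cohomology class does. Together with Proposition \ref{prop:extension}, this proves (1) and (2).

For (3), suppose that $\ab(z)=0$. We can then write $z=f_S^*c$, where $\cl(c)$ vanishes on an open subset $U$ containing $f_S(X)$. Hence $c|_U=0$, and $z=0$. Surjectivity is part of Proposition \ref{prop:abel}.
\end{proof}

\begin{cor}\label{cor:forms}
Keep the assumption on $p$. Let $z$ be a cycle of codimension $p$, with a presentation as in Lemma \ref{lm:presentation}, and put $\omega=\tr\big(e\,(de)^{2p}\big)$. The following conditions are equivalent:
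\begin{enumerate}
\item $z=0$;
\item all the periods of $\omega$ on some neighbourhood of $X$ vanish;
\item $\omega=d(\eta/f)$ for an algebraic form $\eta$ on $P$ and some $f\in\cO(P)$ with $f|_X=1$.
\end{enumerate}
\end{cor}

\begin{proof}
The connection $e\circ d$ on $\cE$ has curvature $e\,(de)^2$, and $e$ commutes with $(de)^2$. By Chern--Weil theory, $\omega$ represents a non-zero multiple of $\ch_p(\cE)$. So the equivalence of (1) and (2) is Theorem \ref{thm:criterion}.

By the Nullstellensatz, every neighbourhood of $X$ contains a principal open subset $P_f$ with $f|_X=1$. By Grothendieck's comparison theorem \cite{Gro66}, the periods of $\omega$ on $P_f$ vanish if and only if $\omega=d(\eta/f^k)$ for some $\eta$ and $k$. We conclude by replacing $f$ with $f^k$.
\end{proof}

\begin{rem}
The space $\CH^p(P)$ is finite dimensional, so that one neighbourhood works for all classes $c$ at once. Thus, for $X$ smooth and $U$ small enough, the image of $\CH^2(P)$ in $\CH^2(X)$ is isomorphic to $W_4H^4(U)$.
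\end{rem}

\subsection{Integral coefficients}

\begin{num}\label{num:MS}
For a smooth variety $V$ and an abelian group $\Lambda$, let $H^n_M(V,\Lambda(2))$ be the motivic cohomology in weight two. One has $H^4_M(V,\ZZ(2))=\CH^2(V,\ZZ)$. The realization maps
\[
H^n_M(V,\Lambda(2))\to H^n(V,\Lambda)
\]
commute with pullbacks and with Bockstein homomorphisms. For $n=3$ and $\Lambda=\QQ/\ZZ$, the realization map is injective. This is a consequence of the Merkurjev--Suslin theorem \cite{MS82}; see \cite{SV00}.
\end{num}

\begin{prop}\label{prop:integral}
Let $X'$ be a Jouanolou torsor over a smooth projective variety $X$. Let $f:X'\to U$ be a morphism to an open subset of a model space. If $c\in\CH^2(U,\ZZ)$ has trivial class in $H^4(U,\ZZ)$, then $f^*c=0$ in $\CH^2(X',\ZZ)$.
\end{prop}

\begin{proof}
The class $c$ is torsion by Proposition \ref{prop:support}. It is therefore the Bockstein of some $\tau\in H^3_M(U,\QQ/\ZZ(2))$. The realization of $\tau$ has Bockstein $\cl(c)=0$, so it lifts to a class $t\in H^3(U,\QQ)$.

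By Lemma \ref{lm:compactification} and Deligne's theorem, $W_3H^3(U)=0$. On the other hand, $H^3(X')=H^3(X)$ is pure of weight $3$. As morphisms of mixed Hodge structures are strict, $f^*t=0$. So $f^*\tau$ has trivial realization, and it vanishes by \ref{num:MS}. Its Bockstein is $f^*c$.
\end{proof}

\begin{cor}\label{cor:surfaces}
Let $z=\sum n_ix_i$ be a zero-cycle with integral coefficients on a smooth projective surface $X$. Let $X'$ be a Jouanolou torsor over $X$, and let $E$ be a vector bundle of rank $r$ on $X'$ such that $[E]-[\cO^r]$ is the pullback of $\sum n_i[\cO_{x_i}]$. Choose a closed immersion of $X'$ in $\Idem_{r,N}\times\Aff^m$ under which $\cE$ restricts to $E$.

Then $z$ is rationally equivalent to zero if and only if $c_2(\cE)=0$ in $H^4(U,\ZZ)$ for some neighbourhood $U$ of $X'$.
\end{cor}

\begin{proof}
If $z$ is rationally equivalent to zero, then $\sum n_i[\cO_{x_i}]=0$ in $K_0(X)$, so that $E$ is stably trivial. By Lemma \ref{lm:nakayama}, $\cE$ is stably trivial on a neighbourhood of $X'$. Conversely, $c_2(E)$ is the pullback of $-z$ by \cite[Ex. 15.3.1]{Ful98}, and Proposition \ref{prop:integral} applies.
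\end{proof}

\begin{cor}\label{cor:oka}
Let $X$ be a smooth closed surface in $\Idem_{r,N}\times\Aff^m$. Then $\cE|_X$ is algebraically trivial if and only if $\cE$ is topologically trivial on $U(\CC)$ for some neighbourhood $U$ of $X$.
\end{cor}

\begin{proof}
The direct implication follows from Lemma \ref{lm:nakayama}. Assume that $\cE$ is topologically trivial on $U(\CC)$.

For the compactification of Lemma \ref{lm:compactification}, we have $\Pic(\overline P)=H^2(\overline P,\ZZ)$. The kernel of $H^2(\overline P,\ZZ)\to H^2(U,\ZZ)$ is generated by the divisors contained in $\overline P\setminus U$. Hence $\Pic(U)$ injects into $H^2(U,\ZZ)$, and $\det\cE|_X$ is trivial.

By Proposition \ref{prop:support}, the class $c_2(\cE|_X)$ is torsion. It vanishes because $\CH^2(X,\ZZ)$ is torsion-free for a smooth affine surface, a consequence of Roitman's theorem (see \cite{Mur94}). Finally, a vector bundle on such a surface is determined by its rank and its Chern classes \cite{MSw76}.
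\end{proof}

\section{Resultants and numerical equivalence}

Throughout this section, we fix an integer $p\geq1$.

\subsection{Polynomials in divisors}

\begin{lm}\label{lm:splitting}
In order to prove $(D_{p-1})$, it is enough to treat cycles which are polynomials in divisor classes.
\end{lm}

\begin{proof}
Let $u_0\in\CH_{p-1}(Y_0)$ be numerically trivial. It is a polynomial in the Chern classes of finitely many vector bundles. Let $\pi:Y\to Y_0$ be the fibre product of their complete flag bundles, and let $\theta$ be a monomial in the Chern roots such that $\pi_*\theta=1$.

The cycle $u=\theta\cdot\pi^*u_0$ has dimension $p-1$, and it is a polynomial in divisors. It is numerically trivial by the projection formula. Since $\pi_*u=u_0$, its homological triviality implies that of $u_0$.
\end{proof}

\begin{num}
Let $Y$ be a smooth projective variety of dimension $n$. We denote by $A\subset H^{2*}(Y,\CC)$ the $\CC$-subalgebra generated by divisor classes. The next lemma expresses an arbitrary element of $A$ as the first non-constant term of a product of linear factors.
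\end{num}

\begin{lm}\label{lm:product}
Let $u\in A$. There exist an integer $M\geq n+p+1$, very ample classes $\ell_1,\dots,\ell_M$ on $Y$, complex numbers $\xi_1,\dots,\xi_M$ and an element $v\in A$ such that
\begin{equation}\label{eq:product}
\prod_{i=1}^M(1+\ell_i+s\xi_i)\equiv v+s^pu \pmod{s^{p+1}}
\end{equation}
in the polynomial ring $A[s]$.
\end{lm}

\begin{proof}
We first show that the elements $(1+b)^{-p}$, with $b$ very ample, span $A$. Let $A^1$ be the complex span of the divisor classes. It has a basis of very ample classes. The positive integral combinations of this basis are very ample, and they are Zariski dense in $A^1$. The map
\[
b\longmapsto(1+b)^{-p}=\sum_{k=0}^n\binom{-p}{k}b^k
\]
is polynomial on $A^1$. So a linear form on $A$ which kills its values at very ample classes kills all its values. Separating homogeneous components, whose coefficients $\binom{-p}{k}$ are non-zero, we see that this form kills $b^k$ for all $b\in A^1$ and all $k$. By polarization, it is zero.

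Choose very ample classes $b_1,\dots,b_r$ such that the elements $(1+b_j)^{-p}$ span $A$ and $rp\geq n+p+1$. The element $v=\prod_j(1+b_j)^p$ is a unit of $A$. We may thus find $\lambda_j\in\CC$ with
\[
\sum_{j=1}^r\lambda_j(1+b_j)^{-p}=v^{-1}u.
\]
It follows that
\[
\prod_{j=1}^r\big((1+b_j)^p+\lambda_js^p\big)
=v\prod_{j=1}^r\big(1+s^p\lambda_j(1+b_j)^{-p}\big)
\equiv v+s^pu\pmod{s^{p+1}}.
\]
It remains to factor each binary form $y^p+\lambda_js^p$ over $\CC$ into $p$ terms of the form $y+s\xi$, and to substitute $y=1+b_j$. This gives \eqref{eq:product} with $M=rp$, each $b_j$ occurring $p$ times among the $\ell_i$.
\end{proof}

\subsection{The complement of a resultant}

\begin{num}\label{num:resultant}
Keep the data of Lemma \ref{lm:product}, and let $\mathcal L_i$ be a very ample line bundle of class $\ell_i$. Put
\[
m=M-n-1,\qquad Z=Y\times\PP^m,\qquad L_i=\mathcal L_i\boxtimes\cO(1).
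\]
Thus $m\geq p$, and we have $M$ very ample line bundles on a variety of dimension $M-1$. We write $h$ for the hyperplane class of $\PP^m$.

Let $V$ be the product of the linear systems $|L_i|$, and let $x_i$ be the hyperplane class of its $i$-th factor. Each factor has dimension at least $m\geq p$. Hence, for $d\leq p$, the group $\CH^d(V)=H^{2d}(V)$ is the space of homogeneous polynomials of degree $d$ in $x_1,\dots,x_M$. Such classes can therefore be evaluated at the point $\xi=(\xi_1,\dots,\xi_M)$ of $\CC^M$.

Consider the incidence variety
\[
\Gamma=\big\{(y,D_1,\dots,D_M)\in Z\times V\ \big|\ y\in D_1\cap\dots\cap D_M\big\},
\]
with its projections $q:\Gamma\to Z$ and $g:\Gamma\to V$. The morphism $q$ is a fibre product of projective bundles. So $\Gamma$ is a smooth projective variety of dimension $\dim V-1$, and the ring $\CH^*(\Gamma)$ is generated over $\CH^*(Z)$ by the $x_i$. The class of $\Gamma$ in $Z\times V$ is $\prod_i(\ell_i+h+x_i)$.

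For $\alpha\in H^{2k}(Z)$ with $0\leq k\leq p-1$, we put
\[
F_\alpha=g_*q^*\alpha=\int_Z\alpha\cdot\prod_{i=1}^M(\ell_i+h+x_i)\ \in H^{2k+2}(V).
\]
The coefficient of $x_i$ in $F_1=g_*[\Gamma]$ is the intersection number of the bundles $L_j$ for $j\neq i$, which is positive. Therefore $T=g(\Gamma)$ is an ample hypersurface, and $U=V\setminus T$ is affine. The equation of $T$ is the resultant of the line bundles $L_i$; see \cite[Chap. 3]{GKZ94}.
\end{num}

\begin{lm}\label{lm:evaluation}
Let $\beta\in H^{2b}(Y)$ and $j\geq0$ be such that $d=b+j+1\leq p$. Then
\[
F_{\beta h^j}(\xi)=
\begin{cases}
0&\text{if }d<p,\\
\int_Y\beta\cdot u&\text{if }d=p.
\end{cases}
\]
\end{lm}

\begin{proof}
Treat $h$ and the $x_i$ as indeterminates, and put
\[
G(h,x)=\int_Y\beta\cdot\prod_{i=1}^M(\ell_i+h+x_i).
\]
This polynomial is homogeneous of degree $M+b-n=m+b+1$. Integration over $\PP^m$ shows that $F_{\beta h^j}$ is the coefficient of $h^{m-j}$ in $G$. By homogeneity, it is also the part of degree $d$ of $G(1,x)$.

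Hence $F_{\beta h^j}(\xi)$ is the coefficient of $s^d$ in $G(1,s\xi)$. By \eqref{eq:product},
\[
G(1,s\xi)\equiv\int_Y\beta\cdot v+s^p\int_Y\beta\cdot u\pmod{s^{p+1}}.
\]
The result follows, since $1\leq d\leq p$.
\end{proof}

\begin{prop}\label{prop:detection}
Assume that $u\in A$ is the class of a numerically trivial cycle of dimension $p-1$. Let $U$ be the affine variety constructed in \ref{num:resultant}. If $\cl:\CH^p(U)\to H^{2p}(U)$ is injective, then $u=0$.
\end{prop}

\begin{proof}
Let $I$ be the kernel of $\CH^p(V)\to\CH^p(U)$. We claim that every element of $I$ vanishes at $\xi$.

The morphism $\Gamma\to T$ is proper and surjective, and our coefficients are rational. So the localization sequence gives $I=g_*\CH^{p-1}(\Gamma)$. By the description of $\CH^*(\Gamma)$ and the projection formula, $I$ is spanned by the products
\[
\mu\cdot F_{\beta h^j},
\]
where $\beta\in H^{2b}(Y)$ is algebraic, $d=b+j+1\leq p$, and $\mu$ is a monomial of degree $p-d$ in the $x_i$. We apply Lemma \ref{lm:evaluation}. If $d<p$, then $F_{\beta h^j}(\xi)=0$. If $d=p$, then $F_{\beta h^j}(\xi)=\int_Y\beta\cdot u$, which is zero because $\beta$ is algebraic and $u$ is numerically trivial. This proves the claim.

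Now let $t\in H^{2p-2}(Y)$ be an arbitrary class. The element $F_t$ of $H^{2p}(V)=\CH^p(V)$ is a pushforward from $\Gamma$ in cohomology, so it is homologically trivial on $U$. By assumption, it then belongs to $I$. The claim and Lemma \ref{lm:evaluation} give
\[
\int_Yt\cdot u=F_t(\xi)=0.
\]
As $t$ is arbitrary, Poincar\'e duality implies that $u=0$.
\end{proof}

\subsection{Equivalence with the standard conjectures}

\begin{thm}\label{thm:equivalence}
The following assertions are equivalent:
\begin{enumerate}
\item for every cycle $z$ of codimension $p$ on a smooth variety and every presentation $(X\subset P,c)$ of $z$, one has $z=0$ if and only if $\cl(c)$ vanishes on a neighbourhood of $X$;
\item the Abel class is injective on $\CH^p(X)$ for every smooth affine variety $X$;
\item the cycle class map is injective on $\CH^p(U)$ for every $N$ and every affine open subset $U$ of $(\PP^1)^N$;
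\item $(D_{p-1})$ holds.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:criterion} shows that (4) implies (1).

Assume (1), and suppose that $\ab(z)=0$. Then $z=f_S^*c$, where $\cl(c)$ vanishes on an open subset containing $f_S(X)$. After enlarging $S$, we may assume that $f_S$ is a closed immersion. Hence $z=0$, which proves (2).

Assume (2). Let $U\subset(\PP^1)^N$ be a non-empty affine open subset, and let $c\in\CH^p((\PP^1)^N)$ be homologically trivial on $U$. By \ref{num:idem}, the model space $(\Idem_{1,2})^N$ is a Jouanolou torsor over $(\PP^1)^N$. The preimage $X$ of $U$ is affine. Let $S$ be the set of the $N$ tautological matrices on $X$, so that $f_S$ is the open immersion of $X$ in $(\Idem_{1,2})^N$. The pair $(S,X)$ shows that $\ab(c|_X)=0$. Therefore $c|_X=0$, and $c|_U=0$ by homotopy invariance. Since every cycle on $U$ extends to $(\PP^1)^N$, this proves (3).

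Finally, assume (3). Let $U$ be an affine open subset of a product $V$ of projective spaces. As $\PP^d$ is the $d$-th symmetric power of $\PP^1$, there is a finite flat surjection $\rho:(\PP^1)^N\to V$. The open subset $\rho^{-1}(U)$ is affine, and $\rho^*$ is injective on $\CH^p(U)$ because $\rho_*\rho^*=\deg\rho$. So the cycle class map is injective on $\CH^p(U)$.

By Proposition \ref{prop:detection}, every numerically trivial cycle of dimension $p-1$ which is a polynomial in divisors is then homologically trivial. Lemma \ref{lm:splitting} gives (4).
\end{proof}

Over $\CC$, homological and numerical equivalence agree on all smooth projective varieties if and only if the standard conjecture of Lefschetz type holds for all of them, and the other standard conjectures then follow \cite{Kle94}. Letting $p$ vary, we obtain our last statement.

\begin{cor}
The following assertions are equivalent:
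\begin{enumerate}
\item Grothendieck's standard conjectures hold over $\CC$;
\item the Abel class is injective on the Chow ring of every smooth affine variety;
\item on every affine open subset of a power of $\PP^1$, rational and homological equivalence agree with rational coefficients.
\end{enumerate}
\end{cor}

\end{document}
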